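\documentclass{amsart}

\usepackage{amsmath,amstext,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\D}{{\mathbb D}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Almost Normal Operators without Hyperinvariant Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a diagonal operator whose spectrum is the closure of a bounded plane
domain, and let $\cI$ be any symmetrically normed ideal other than the trace
class. We construct $K$ in $\cI$, of arbitrarily small norm, such that $D+K$ has
trace-class self-commutator and no non-trivial closed hyperinvariant subspace.
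Thus the hyperinvariant subspace problem has a negative answer for almost normal
operators, and for perturbations of normal operators by the Schatten class
$\cS_p$, for every $p>1$. The exclusion of the trace class is necessary.
\end{abstract}

\maketitle

\section{INTRODUCTION}

A closed subspace of a separable complex Hilbert space is {\it hyperinvariant}
for a bounded operator $T$ if it is invariant under every operator commuting
with $T$. The spectral theorem provides non-trivial hyperinvariant subspaces for
every non-scalar normal operator, and it is an old question how much normality
is really needed. Two standard ways to weaken it use the Schatten classes
$\cS_p$. One may assume that $T=N+K$ with $N$ normal and $K\in\cS_p$, or that $T$
is {\it almost normal}, meaning that $[T^*,T]=T^*T-TT^*$ lies in the trace class
$\cS_1$.

Non-scalar operators of the first kind have non-trivial hyperinvariant subspaces,
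for all $p<\infty$, if the spectrum of $N$ lies on a smooth arc; see Chapter 6 of
\cite{RR}. When the spectrum is a disk, even rank-one perturbations of diagonal
operators proved difficult (\cite{FJKP}, \cite{FX}, \cite{GG}). Recently K. Guo,
C. Jiang, P. Wang and Z. Zhu \cite{GJWZ} showed that $N+K$ has a non-trivial
hyperinvariant subspace whenever $K\in\cS_1$ and $\sigma(N)$ has Hausdorff
dimension greater than one. In the other direction, a non-zero operator without
such subspaces was constructed by OpenAI \cite{OA}, and the argument was
simplified by V. M\"uller and Y. Tomilov \cite{MT}. The operator of \cite{OA} is
quasinilpotent. Its self-commutator therefore cannot be compact, for then the
operator itself would be compact, contrary to Lomonosov's theorem \cite{Lo}. We
know of no earlier counterexample which is almost normal, or which is a
Hilbert--Schmidt perturbation of a normal operator.

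We construct one with both properties. More precisely, if $D$ is any diagonal
operator whose spectrum is the closure of a bounded domain, and $\cI\neq\cS_1$ is
a symmetrically normed ideal, then arbitrarily small $\cI$-perturbations of $D$
are almost normal and have no non-trivial hyperinvariant subspace
(Theorem~\ref{main}). So for these $D$ the theorem of \cite{GJWZ} fails for every
symmetrically normed ideal larger than $\cS_1$. Our operators do have invariant
subspaces, and we do not decide the invariant subspace problem for either class.

Section 2 contains two lemmas on matrices. In Section 3 we produce nearly normal
triangular Toeplitz matrices with prescribed approximate eigenvalues far from
their spectrum. In Section 4 these are assembled into an operator $T$ which, for
every $n$, is similar to a finite direct sum of copies of an operator $T_n$ with
many reducing subspaces. Decomposing a hyperinvariant subspace by commuting
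projections and then comparing the pieces is the strategy of \cite{OA}.
Successive ampliations with very small couplings are used in the counterexample
to the invariant subspace problem \cite{Cl}, explained in \cite{Tao}. We need no
results from those papers, and our way of comparing the pieces is different.
Each hyperinvariant subspace $M$ determines a sequence of distances. If $M\neq0$,
their squares are summable, and the sum turns out to be at most half of itself.

\section{SYMMETRIC NORMS AND WEIGHTED LEAST SQUARES}

A {\it symmetrically normed ideal} is a non-zero ideal $\cI$ of compact operators
which is complete in a norm satisfying
$\|AXB\|_{\cI}\leq\|A\|\|X\|_{\cI}\|B\|$, with $\|X\|_{\cI}=\|X\|$ for $X$ of
rank one; see \cite{GK}. One has $\|X\|\leq\|X\|_{\cI}\leq\|X\|_1$, where
$\|\cdot\|_1$ is the trace norm. Until the end of Section 4.4 we fix such an
ideal $\cI\neq\cS_1$. This hypothesis enters only through the following standard
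observation, which also underlies Kuroda's form \cite{Ku} of the Weyl--von
Neumann theorem.

\begin{lemma}\label{ideal}
Given $C,\eps>0$ there is $\delta>0$ such that every finite-rank $X$ with
$\|X\|\leq\delta$ and $\|X\|_1\leq C$ satisfies $\|X\|_{\cI}<\eps$.
\end{lemma}
\begin{proof}
Let $u_n$ be the $\cI$-norm of a projection of rank $n$. We use Ky Fan's
dominance principle: $\|X\|_{\cI}\leq\|Y\|_{\cI}$ for finite-rank $X$ and $Y$ if
each partial sum of the singular values of $X$ is at most the corresponding sum
for $Y$. It gives $\|X\|_{\cI}\geq (u_n/n)\|X\|_1$ when $X$ has rank $n$. Since
$\cI\neq\cS_1$, we must have $\inf_n u_n/n=0$. For $X$ as in the statement, the
same principle gives $\|X\|_{\cI}\leq(\delta+C/n)u_n$ for every $n$. Choose first
$n$ and then $\delta$.
\end{proof}

Now let $k_i$, $i\in I$, be finitely many vectors in a finite-dimensional Hilbert
space $F$. For $A\subset I$ let $Q_A$ be the orthogonal projection onto the span
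of $\{k_i:i\in A\}$. Given weights $\sigma_i\in[0,\infty]$, put
\begin{equation}\label{defg}
g_{\sigma}(\xi)=\inf_{t\in F}\Big(\|\xi-t\|^2+\sum_{i\in I}\sigma_i|\ip{t}{k_i}|^2\Big),
\end{equation}
with the convention $\infty\cdot0=0$. The next lemma rests on the known fact that
a weighted least squares problem is a determinantal average of interpolation
problems; see \cite{BT} and \cite{DKM}.

\begin{lemma}\label{average}
If $\|Q_A\xi\|^2\leq2\|Q_A\xi'\|^2$ for all $A\subset I$, then
$g_{\sigma}(\xi)\leq2g_{\sigma}(\xi')$ for all weights $\sigma$.
\end{lemma}
\begin{proof}
Suppose first that the weights are finite, and let $X=\sum_i\sigma_ik_ik_i^*$.
The infimum is attained at $t=(1+X)^{-1}\xi$, and
$g_{\sigma}(\xi)=\|\xi\|^2-\ip{(1+X)^{-1}\xi}{\xi}$. Let $w_A\geq0$ be the Gram
determinant of the vectors $\sqrt{\sigma_i}\,k_i$, $i\in A$, with
$w_{\emptyset}=1$. Expansion in principal minors gives
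$$\det(1+X)=\sum_Aw_A,\qquad
\det(1+X+\xi\xi^*)=\sum_Aw_A\big(1+\|\xi-Q_A\xi\|^2\big).$$
The quotient of the second determinant by the first is
$1+\ip{(1+X)^{-1}\xi}{\xi}$. Hence
$$g_{\sigma}(\xi)=\frac{\sum_Aw_A\|Q_A\xi\|^2}{\sum_Aw_A}.$$
The numbers $w_A$ do not depend on $\xi$, so the conclusion follows.

In general, replace $\sigma_i$ by $\min(\sigma_i,m)$ and let $m\to\infty$. The
minimizers stay bounded, and any of their limit points is orthogonal to each
$k_i$ with $\sigma_i=\infty$. Thus the minima converge to $g_{\sigma}(\xi)$, and
likewise for $\xi'$.
\end{proof}

\section{NEARLY NORMAL TOEPLITZ MATRICES}

Fix a bounded domain $G$, that is, a non-empty bounded connected open subset of
$\C$, and let $\D$ be the open unit disk. We identify $\C^L$ with the polynomials
of degree less than $L$, taking $1,z,\dots,z^{L-1}$ as orthonormal basis. For
$0\leq r\leq1$ let $J_r$ be multiplication by $z$ modulo $z^L-r^L$. Each $J_r$ is
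a contraction. We write $J=J_0$ for the nilpotent shift and $U=J_1$ for the
cyclic shift, which is unitary.

It is well known that truncated geometric sequences are approximate eigenvectors
of the Toeplitz matrices $\varphi(J)$; see \cite{RT}. We choose symbols $\varphi$
whose ranges are thin neighborhoods of finitely many arcs. The small area of the
range makes $\varphi(J)$ nearly normal, however large $L$ may be.

\begin{prop}\label{blocks}
Let $\lambda_1,\dots,\lambda_d\in G$, where $d\geq2$ and repetitions are allowed,
and let $\eps>0$. There are an even integer $L$, vectors $v_1,\dots,v_d\in\C^L$,
and functions $\varphi_1,\dots,\varphi_d$ analytic near $\overline{\D}$, with
$\varphi_k(\overline{\D})\subset G$ and $\varphi_k(0)=\lambda_k$, such that for
all $j$ and $k$:
\begin{itemize}
\item[(i)] $\|[\varphi_k(J)^*,\varphi_k(J)]\|_1<\eps$.
\item[(ii)] $\|\varphi_k(J)-\varphi_k(U)\|_{\cI}<\eps$.
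\item[(iii)] $\|(\varphi_k(J)-\lambda_j)v_j\|<\eps$.
\item[(iv)] For $0\leq m<L$, the modulus of the coefficient of $z^m$ in $v_j$ is
positive and independent of $j$. For $m=L/2-1$ it is at least $2$.
\end{itemize}
\end{prop}
\begin{proof}
We first take $G=\D$. For $0<\rho<1$ let
$$\tau=\Big(\log\frac1{1-\rho^2}\Big)^{-1},\qquad
\ell(z)=\tau\log\frac1{1-\rho z}=\tau\sum_{m\geq1}\frac{\rho^m}{m}z^m,$$
and let $\zeta_j=e^{2\pi ij/d}$. We have $\ell(\rho)=1$, and $\tau\to0$ as
$\rho\to1$. The matrix with entries $\ell(\rho\zeta_i\overline{\zeta_j})$
therefore tends to the identity. So for $\rho$ near $1$ we can choose $c_{kj}$ so
that
$$\psi_k(z)=\lambda_k+\sum_{j=1}^dc_{kj}\,\ell(\overline{\zeta_j}z)
\quad\mbox{satisfies}\quad\psi_k(\rho\zeta_j)=\lambda_j\ \mbox{ for all }j.$$
Moreover $c_{kj}\to\lambda_j-\lambda_k$, and we may assume
$\sum_j|c_{kj}|\leq C$, where $C=3d$.

Every value of $\ell$ on $\overline{\D}$ lies within $O(\tau)$ of $[0,1]$. For
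each $z\in\overline{\D}$ we have $|\zeta_j-\rho z|\geq\sin(\pi/d)$, and hence
$\ell(\overline{\zeta_j}z)=O(\tau)$, for all $j$ with at most one exception. Thus
$\psi_k(\overline{\D})$ lies within $o(1)$ of the union of the segments
$[\lambda_k,\lambda_j]$, and is contained in $\D$ when $\rho$ is near $1$.

Fix $k$ and write $\psi_k=\sum a_mz^m$. Then
\begin{equation}\label{dirichlet}
\sum_{m\geq1}m|a_m|^2\leq C^2\tau^2\sum_{m\geq1}\frac{\rho^{2m}}{m}=C^2\tau.
\end{equation}
The Hankel matrix $\big(\tau\rho^{i+j+1}/(i+j+1)\big)_{i,j\geq0}$ is positive
semidefinite. Its norm is at most $\pi\tau$, by Hilbert's inequality, and its
trace $\frac{\tau}{2}\log\frac{1+\rho}{1-\rho}$ tends to $\frac12$. Rotating the
variable of $\ell$ multiplies this matrix on both sides by diagonal unitaries.
Hence for $\rho$ near $1$ the matrix $H=(a_{i+j+1})_{i,j\geq0}$ satisfies
\begin{equation}\label{hankel}
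\|H\|\leq\pi C\tau,\qquad\|H\|_1\leq C.
\end{equation}
Let $\delta$ be given by Lemma~\ref{ideal} for $2C$ and $\eps$. We now fix $\rho$
so that all of the above holds for every $k$, and so that $\pi C\tau<\delta$ and
$2C^2\tau<\eps$. Let $\varphi_k$ be the Taylor polynomial of $\psi_k$ of degree
$L-1$, where $L$ is large and even. Then $\varphi_k(\overline{\D})\subset\D$ and
$\varphi_k(J)=\psi_k(J)$.

The matrix $\varphi_k(J)$ is the compression $PWP$ of the normal operator $W$ of
multiplication by $\varphi_k$ on $L^2(\partial\D)$. Its self-commutator is
$$PW(1-P)W^*P-PW^*(1-P)WP.$$
Both terms are positive with trace $\sum_{m<L}m|a_m|^2$, so (i) follows from
Equation~(\ref{dirichlet}).

If we reverse the order of the columns of $\varphi_k(U)-\varphi_k(J)$, we obtain
the matrix whose $(i,j)$ entry is $a_{i+j+1}$ for $i+j+1<L$ and zero otherwise.
The $a_m$ decay geometrically, so this matrix converges to $H$ in trace norm as
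$L\to\infty$. Thus (ii) holds for large $L$, by Equation~(\ref{hankel}) and
Lemma~\ref{ideal}.

Finally, put $w_j=\rho\zeta_j$ and
$$v_j=\rho^{-3L/4}\sum_{m=0}^{L-1}w_j^{L-1-m}z^m.$$
Then $\|(J-w_j)v_j\|=\rho^{L/4}$. The function $(\psi_k-\lambda_j)/(z-w_j)$ is
analytic near $\overline{\D}$ and does not depend on $L$. So (iii) holds for
large $L$. So does (iv), since the coefficient of $z^{L/2-1}$ has modulus
$\rho^{-L/4}$.

For general $G$, dilating a covering map of $\D$ onto $G$ gives a function
$f=\sum f_mz^m$, analytic near $\overline{\D}$, with $f(\overline{\D})\subset G$
and $\lambda_j=f(\lambda_j')$ for some $\lambda_j'\in\D$. Let $c=\sum m|f_m|$.
For contractions $B$, $B'$ and $|\lambda|\leq1$, telescoping gives
$$\|[f(B)^*,f(B)]\|_1\leq c^2\|[B^*,B]\|_1,\qquad
\|f(B)-f(B')\|_{\cI}\leq c\|B-B'\|_{\cI},$$
and $\|(f(B)-f(\lambda))v\|\leq c\|(B-\lambda)v\|$. Apply the case of the disk to
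the points $\lambda_j'$, with a smaller $\eps$. The resulting matrices
$\varphi_k(J)$ and $\varphi_k(U)$ are contractions, so the functions
$f\circ\varphi_k$ have the required properties.
\end{proof}

Next we split the single eigenvalue of $\varphi_k(J)$.

\begin{prop}\label{split}
Keep the notation of Proposition~\ref{blocks} and let $\theta>0$. There are an
invertible matrix $S$, and diagonal matrices $\Theta_1,\dots,\Theta_d$ with
diagonal entries in $G$, such that
$$\|\Theta_k-\lambda_k\|<\theta\quad\mbox{and}\quad
\|S^{-1}\Theta_kS-\varphi_k(J)\|<\theta.$$
Moreover, if $Q_A$ denotes the projection onto the span of $\{S^*z^i:i\in A\}$,
for $A\subset\{0,\dots,L-1\}$, then for all $j$ and $j'$:
\begin{itemize}
\item[(i)] $\|Q_Av_j\|^2\leq2\|Q_Av_{j'}\|^2$ for every $A$.
\item[(ii)] If $|A|\geq L/2$, then
$\|v_j-t\|^2+\sum_{i\in A}|\ip{St}{z^i}|^2\geq1$ for all $t\in\C^L$.
\end{itemize}
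\end{prop}
\begin{proof}
Let $\eta=e^{2\pi\sqrt{-1}/L}$. For $0<r<1$ and $s>0$ define $S$ by
$\ip{St}{z^i}=s\,t(r\eta^i)$, and let $\Theta_k$ have diagonal entries
$\varphi_k(r\eta^i)$. Then $S^{-1}\Theta_kS=\varphi_k(J_r)$, and the two norm
estimates hold for small $r$.

The kernel of $Q_A$ consists of the polynomials in $\C^L$ divisible by
$\prod_{i\in A}(z-r\eta^i)$. Thus $Q_A$ does not depend on $s$, and as $r\to0$ it
converges to the projection onto the polynomials of degree less than $|A|$. By
Proposition~\ref{blocks}(iv), the limit of $\|Q_Av_j\|^2$ is independent of $j$,
is positive if $A\neq\emptyset$, and is at least $4$ if $|A|\geq L/2$. Fix $r$ so
small that the norm estimates and (i) hold, and that $\|Q_Av_j\|^2\geq2$ whenever
$|A|\geq L/2$. Then take $s$ so large that
$\sum_{i\in A}|\ip{St}{z^i}|^2\geq\|Q_At\|^2$ for all $A$ and $t$. Since
$\|v_j-t\|^2+\|Q_At\|^2\geq\frac12\|Q_Av_j\|^2$, we obtain (ii).
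\end{proof}

\section{AN ALMOST NORMAL OPERATOR WITH TRANSITIVE COMMUTANT}

We keep $G$ and $\cI$ as above and fix $0<\eps<1$. Our operator will be a block
triangular matrix whose diagonal entries are all similar to one multiplication
operator $N$ on a Cantor set.

\subsection{THE CHOICE OF PARAMETERS}
We choose inductively even integers $L_n$, and put
$\cC_n=\prod_{m=1}^n\{0,\dots,L_m-1\}$. The set $\cC_0$ has one element. For
$\alpha\in\cC_n$ we write $|\alpha|=n$. The {\it children} of $\beta\in\cC_{n-1}$
are its $L_n$ extensions in $\cC_n$. Let $E_n$ be the Hilbert space with
orthonormal basis $\{e_{\delta}:\delta\in\cC_n\}$. Grouping the children of each
$\beta$, we write
\begin{equation}\label{grouping}
E_n=\bigoplus_{\beta\in\cC_{n-1}}\C^{L_n}.
\end{equation}

Stage $n$ will produce points $\lambda_{\delta}\in G$ for $\delta\in\cC_n$,
vectors $\xi_{\alpha}\in E_n$ for $\alpha\in\cC_{n-1}$, operators $B_n$, $B_n'$,
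$S_n$ on $E_n$, and a number $\kappa_n$ in $(0,1]$. To keep track of sizes, let
$\nu_0=a_0=s_0=b_0=1$ and $\eps_0=\eps$, and for $n\geq1$ let
$$\nu_n=|\cC_{n-1}|\sum_{m<n}\nu_m,\qquad
\eps_n=\frac{2^{-n}\eps}{\nu_nb_{n-1}},\qquad
a_n=1+\max_{|\alpha|<n}\|\xi_{\alpha}\|,$$
$$s_n=\max(\|S_n\|,\|S_n^{-1}\|),\qquad b_n=s_n(1+b_{n-1}a_n).$$
Note that $\eps_n$ is known before stage $n$ begins.

At stage $0$, attach any point of $G$ to the element of $\cC_0$, let $B_0=B_0'$
be multiplication by that point, and let $S_0=1$ and $\kappa_0=1$.

At stage $n\geq1$, form a list consisting of the points $\lambda_{\alpha}$,
$\alpha\in\cC_{n-1}$, followed by a finite subset of $G$ which is $1/n$-dense in
$\overline G$. Apply Proposition~\ref{blocks} to this list, with tolerance
$\eps_n/|\cC_{n-1}|$. This gives $L_n$, and in particular a function
$\varphi_{\alpha}$ and a vector $v_{\alpha}$ for each $\alpha\in\cC_{n-1}$.
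Relative to Equation~(\ref{grouping}), put
$$B_n=\bigoplus_{\beta}\varphi_{\beta}(J),\qquad
B_n'=\bigoplus_{\beta}\varphi_{\beta}(U),\qquad
\xi_{\alpha}=\bigoplus_{\beta}v_{\alpha}.$$
Then $B_n'$ is normal, $\sigma(B_n')\subset G$, and
\begin{equation}\label{Bn}
\|[B_n^*,B_n]\|_1\leq\eps_n,\qquad\|B_n-B_n'\|_{\cI}\leq\eps_n,\qquad
\|(B_n-\lambda_{\alpha})\xi_{\alpha}\|\leq\eps_n.
\end{equation}
By parts (ii)--(iv) of Proposition~\ref{blocks}, each point of the list is within
$2\eps_n$ of $\sigma(B_n')$. Now apply Proposition~\ref{split} with $\theta$
equal to
\begin{equation}\label{theta}
\theta_n=\frac{\eps_n}{a_n\,|\cC_n|\,\max_{m<n}s_m^2}.
\end{equation}
Let $S_n=\bigoplus_{\beta}S$, and let $\lambda_{\delta}$, $\delta\in\cC_n$, be the
diagonal entries of $\bigoplus_{\beta}\Theta_{\beta}$. Last, choose
$\kappa_n\in(0,1]$ so that
\begin{equation}\label{kappa}
\kappa_n^2\|S_n\xi_{\alpha}\|^2\leq2^{-n-1}\qquad(\alpha\in\cC_{n-1}).
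\end{equation}
This completes the induction. Both $\eps_n$ and $\theta_n$ decrease by a factor of
at least $2$ at each stage.

Give $\Omega=\prod_{n\geq1}\{0,\dots,L_n-1\}$ the uniform product probability
measure $\mu$, and let $E=L^2(\mu)$. We regard each $\alpha\in\cC_n$ as a cylinder
set and identify $e_{\alpha}$ with $\mu(\alpha)^{-1/2}1_{\alpha}$. The spaces
$E_n$ then increase and have dense union in $E$. Let $P_n$ be the projection onto
$E_n$, and extend $S_n$ by the identity on $E\ominus E_n$.

Let $N^{(n)}$ be multiplication by
$\sum_{\delta\in\cC_n}\lambda_{\delta}1_{\delta}$ on $E$. Since
$\|N^{(n)}-N^{(n-1)}\|\leq\theta_n$, these operators converge to a multiplication
operator $N$, and
\begin{equation}\label{Nconv}
\|N-N^{(n-1)}\|\leq2\theta_n.
\end{equation}
Put $N_n=S_n^{-1}NS_n$. As $N^{(m-1)}$ commutes with $P_{m-1}$ and $P_m$, we may
define a diagonal operator on $E\ominus E_n$, with eigenvalues in $G$, by
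$$\Delta_n=\bigoplus_{m>n}N^{(m-1)}|_{E_m\ominus E_{m-1}}.$$

\begin{lemma}\label{Nn}
For $n\geq0$ we have $a_n\|N_n-B_n\oplus\Delta_n\|_1\leq3\eps_n$.
\end{lemma}
\begin{proof}
Write $N=(N^{(n)}|_{E_n}\oplus\Delta_n)+R_n$, so that
$$R_n=(N-N^{(n)})P_{n+1}+\sum_{m\geq n+2}(N-N^{(m-1)})(P_m-P_{m-1}).$$
By Equations~(\ref{theta}) and (\ref{Nconv}),
$$a_n\|S_n^{-1}R_nS_n\|_1\leq2a_ns_n^2\sum_{m>n}|\cC_m|\theta_m
\leq2\sum_{m>n}\eps_m\leq2\eps_n.$$
The remaining difference $S_n^{-1}N^{(n)}S_n|_{E_n}-B_n$ is zero if $n=0$, and
otherwise has trace norm at most $|\cC_n|\theta_n\leq\eps_n/a_n$.
\end{proof}

\subsection{THE OPERATOR $T$}
A {\it word} is a finite sequence $w=\alpha_1\alpha_2\cdots\alpha_k$ of cylinders
with $|\alpha_1|<\cdots<|\alpha_k|$. The cylinders need not be nested. We put
$n(w)=|\alpha_k|+1$, and $n(\emptyset)=0$ for the empty word. There are exactly
$\nu_n$ words with $n(w)=n$. Let
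$$\cH=\bigoplus_wE,$$
the sum being over all words. We call $x_{\emptyset}$ the {\it top} of
$x=(x_w)$, and we identify $E$ with the summand indexed by $\emptyset$.

For $x\in\cH$ define vectors $\widehat x_w\in E$ by
$\widehat x_{\emptyset}=x_{\emptyset}$ and
\begin{equation}\label{hat}
\widehat x_{w\alpha}=S_n\big(x_{w\alpha}-\kappa_{n(w)}
\ip{\widehat x_w}{e_{\alpha}}\xi_{\alpha}\big),\qquad n=|\alpha|+1.
\end{equation}
By induction, $\|\widehat x_w\|\leq b_{n(w)}\|x\|$, and the vectors $\widehat x_w$
together determine $x$.

\begin{prop}\label{defT}
There is a unique bounded operator $T$ on $\cH$ such that
\begin{equation}\label{intertwine}
\widehat{(Tx)}_w=N\widehat x_w\quad\mbox{for all }x\mbox{ and }w.
\end{equation}
There is a diagonal operator $D'$ with spectrum $\overline G$ such that
$\|T-D'\|_{\cI}\leq13\eps$. Moreover $\|[T^*,T]\|_1\leq C_G\,\eps$, where $C_G$
depends only on $G$.
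\end{prop}
\begin{proof}
By induction on the length of the word, Equation~(\ref{intertwine}) is equivalent
to $(Tx)_{\emptyset}=Nx_{\emptyset}$ and
$$(Tx)_{w\alpha}=N_nx_{w\alpha}+\kappa_{n(w)}\Big[
\ip{(N-\lambda_{\alpha})\widehat x_w}{e_{\alpha}}\xi_{\alpha}
-\ip{\widehat x_w}{e_{\alpha}}(N_n-\lambda_{\alpha})\xi_{\alpha}\Big],$$
where $n=|\alpha|+1$. By Equations~(\ref{Bn}), (\ref{theta}), (\ref{Nconv}) and
Lemma~\ref{Nn},
$$\|(N-\lambda_{\alpha})^*e_{\alpha}\|\,\|\xi_{\alpha}\|\leq2\eps_n,\qquad
\|(N_n-\lambda_{\alpha})\xi_{\alpha}\|\leq4\eps_n.$$
So the bracket, as a function of $x$, is an operator of rank at most two and trace
norm at most $6b_{n-1}\eps_n$. The sum of these bounds over all non-empty words is
$6\sum_{n\geq1}\nu_nb_{n-1}\eps_n=6\eps$. Put
$$T'=\bigoplus_w\big(B_{n(w)}\oplus\Delta_{n(w)}\big),\qquad
D'=\bigoplus_w\big(B'_{n(w)}\oplus\Delta_{n(w)}\big).$$
By von Neumann's inequality, $\|T'\|\leq\sup_G|z|$. Lemma~\ref{Nn} now shows that
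the formulas above define a bounded operator $T$, with
$$\|T-T'\|_1\leq6\eps+3\sum_{n\geq0}\nu_n\eps_n\leq12\eps.$$
Equation~(\ref{Bn}) gives $\|T'-D'\|_{\cI}\leq\eps$ and
$\|[T'^*,T']\|_1\leq\eps$, and both estimates for $T$ follow. Finally, $D'$ is
diagonal, and its eigenvalues form a dense subset of $G$ by our choice of lists.
\end{proof}

\subsection{SELF-SIMILARITY}
Let $\cH_n$ be the sum of those copies of $E$ in $\cH$ indexed by the empty word
and by the words $\alpha_1\cdots\alpha_k$ with $|\alpha_1|\geq n$. This set of
words contains every initial segment of each of its members. So
Equation~(\ref{hat}) makes sense within $\cH_n$, and the compression $T_n$ of $T$
to $\cH_n$ is characterized by Equation~(\ref{intertwine}) for these words. Of
course $\cH_0=\cH$ and $T_0=T$.

For $\delta\in\cC_n$ let $\Pi_{\delta}$ be the projection on $\cH_n$ which
multiplies the top by $1_{\delta}$, keeps the coordinates with
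$\alpha_1\subset\delta$, and deletes the others. The $\Pi_{\delta}$ are mutually
orthogonal and sum to the identity. By Equation~(\ref{hat}), $\Pi_{\delta}$ acts
on the vectors $\widehat x_w$ by the same rule as on the $x_w$. Hence it commutes
with $T_n$.

Let $\Gamma_n$ be the invertible operator on $\cH_n$ which applies $S_n$ to the
top and multiplies every other coordinate by $\kappa_n^{-1}$. If $x\in\cH_n$ and
$|\alpha|\geq n$, the {\it branch} of $x$ at $\alpha$ is the vector
$x[\alpha]\in\cH_{|\alpha|+1}$ with coordinates $x[\alpha]_u=x_{\alpha u}$. Thus
$x$ is the orthogonal sum of its top and its branches.

\begin{lemma}\label{selfsim}
For $n\geq1$, define
$\Phi_n:\cH_{n-1}\to\cH_n\oplus\bigoplus_{\alpha\in\cC_{n-1}}\cH_n$ by
$$\Phi_nx=\Big(x|_{\cH_n},\ \big(\Gamma_n(x[\alpha]-
\ip{x_{\emptyset}}{e_{\alpha}}\xi_{\alpha})\big)_{\alpha}\Big),$$
where $x|_{\cH_n}$ is the projection of $x$ on $\cH_n$. Then $\Phi_n$ is
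invertible, and $\Phi_nT_{n-1}\Phi_n^{-1}$ is a direct sum of copies of $T_n$.
\end{lemma}
\begin{proof}
The map $\Phi_n$ is a finite triangular operator matrix with invertible diagonal
entries. Let $y$ be the component of $\Phi_nx$ indexed by $\alpha$. Then
$y_{\emptyset}=\widehat x_{\alpha}$, and $y_u=\kappa_n^{-1}x_{\alpha u}$ for
$u\neq\emptyset$. Since $\kappa_0=1$ and $n(\alpha)=n$, Equation~(\ref{hat}) gives
$\widehat y_u=\kappa_n^{-1}\widehat x_{\alpha u}$ when $u$ has one letter. The
same identity follows for all $u\neq\emptyset$ by induction, because
$n(\alpha u)=n(u)$. The conclusion is now immediate from
Equation~(\ref{intertwine}).
\end{proof}

\subsection{THE HYPERINVARIANT SUBSPACES OF $T$}
Let $M=M_0$ be a hyperinvariant subspace for $T$. A hyperinvariant subspace of a
finite direct sum of copies of an operator is the direct sum of copies of one
hyperinvariant subspace of that operator, as one sees by applying matrix units.
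Lemma~\ref{selfsim} therefore yields, successively, hyperinvariant subspaces $M_n$
for $T_n$ such that $\Phi_nM_{n-1}$ is a direct sum of copies of $M_n$. Put
$Y_n=\Gamma_n^{-1}M_n$. For $x\in\cH_{n-1}$ we then have
\begin{equation}\label{recursion}
x\in M_{n-1}\iff
\left\{\begin{array}{l}
x|_{\cH_n}\in M_n,\ \mbox{and}\\[1mm]
x[\alpha]-\ip{x_{\emptyset}}{e_{\alpha}}\xi_{\alpha}\in Y_n
\mbox{ for all }\alpha\in\cC_{n-1}.
\end{array}\right.
\end{equation}
Iterating this gives three facts.
\begin{itemize}
\item[(a)] The linear manifold $V=\{x_{\emptyset}:x\in M_n\}$ is the same for all
$n$.
\item[(b)] If $x\in M_n$ and $|\alpha|\geq n$, then
$x[\alpha]-\ip{x_{\emptyset}}{e_{\alpha}}\xi_{\alpha}\in Y_{|\alpha|+1}$.
\item[(c)] If $x\in\cH_n$ has top zero and $x[\alpha]\in Y_{|\alpha|+1}$ for all
$|\alpha|\geq n$, then $x\in M_n$.
\end{itemize}
For (a), note that a vector in $M_n$ with top $f$ extends to a vector in $M_{n-1}$
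by adjoining the branches $\ip{f}{e_{\alpha}}\xi_{\alpha}$. For (c), first treat
vectors with finitely many non-zero branches, and then use that $M_n$ is closed.

For $\alpha\in\cC_{n-1}$ let $\xi_{\alpha}'$ be the projection of $\xi_{\alpha}$
on $\cH_n\ominus Y_n$, and put
$$h_n=\max_{\alpha\in\cC_{n-1}}\|\xi_{\alpha}'\|^2
=\max_{\alpha\in\cC_{n-1}}\operatorname{dist}(\xi_{\alpha},Y_n)^2.$$
Although the $\xi_{\alpha}$ have different approximate eigenvalues, their
distances to $Y_n$ are comparable.

\begin{prop}\label{compare}
For all $\alpha\in\cC_{n-1}$ we have $\|\xi_{\alpha}'\|^2\geq h_n/2$.
\end{prop}
\begin{proof}
For $\delta\in\cC_n$ let $Z_{\delta}=\Pi_{\delta}\cH_n\ominus\C e_{\delta}$. Then
$\cH_n=E_n\oplus\bigoplus_{\delta}Z_{\delta}$, and $\Gamma_n$ maps each
$Z_{\delta}$ onto itself. Since $M_n$ is invariant under the $\Pi_{\delta}$, a
vector $t+\sum y_{\delta}$, with $t\in E_n$ and $y_{\delta}\in Z_{\delta}$, lies
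in $Y_n$ exactly when
$$\ip{S_nt}{e_{\delta}}e_{\delta}+\Gamma_ny_{\delta}\in M_n
\quad\mbox{for all }\delta.$$
Let $\sigma_{\delta}$ be the infimum of $\|y\|^2$ over those $y\in Z_{\delta}$
with $e_{\delta}+\Gamma_ny\in M_n$, and $\sigma_{\delta}=\infty$ if there are
none. For $\xi\in E_n$ it follows that
$\operatorname{dist}(\xi,Y_n)^2=g_{\sigma}(\xi)$, where $g_{\sigma}$ is defined by
Equation~(\ref{defg}) with $F=E_n$ and $k_{\delta}=S_n^*e_{\delta}$.

The projections $Q_A$ associated with these vectors are direct sums relative to
Equation~(\ref{grouping}). So Proposition~\ref{split}(i) gives
$\|Q_A\xi_{\alpha'}\|^2\leq2\|Q_A\xi_{\alpha}\|^2$ for all $A\subset\cC_n$ and
$\alpha,\alpha'\in\cC_{n-1}$. Now apply Lemma~\ref{average}.
\end{proof}

For $f\in E$, let $\Lambda_nf$ be the vector with top $f$ and branches
$\ip{f}{e_{\alpha}}\xi_{\alpha}'$, $|\alpha|\geq n$. It belongs to $\cH_n$ when
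these branches are square-summable. In any case Proposition~\ref{compare} gives
\begin{equation}\label{twosided}
\frac12\sum_{m>n}h_m\|P_{m-1}f\|^2\leq\|\Lambda_nf-f\|^2
\leq\|f\|^2\sum_{m>n}h_m.
\end{equation}

\begin{prop}\label{summable}
If $M\neq0$, then $\sum_mh_m<\infty$, and $V$ is a non-zero closed subspace of
$E$. Moreover $\Lambda_nV\subset M_n$ for every $n$.
\end{prop}
\begin{proof}
Suppose $V=0$. By (b), $\Gamma_{|\alpha|+1}x[\alpha]\in M_{|\alpha|+1}$ whenever
$x\in M_n$ and $|\alpha|\geq n$. Induction on the length of $w$ then shows that
$x_w=0$ for all $n$ and all $x\in M_n$. This contradicts $M\neq0$.

Now let $x\in M_n$ have top $f$. By (b), the projection of $x[\alpha]$ on the
orthogonal complement of $Y_{|\alpha|+1}$ is $\ip{f}{e_{\alpha}}\xi_{\alpha}'$.
Hence $\|\Lambda_nf\|\leq\|x\|$. By (c), $x-\Lambda_nf\in M_n$, and so
$\Lambda_nf\in M_n$.

Take $f\neq0$ in $V$. Since $\|P_{m-1}f\|\to\|f\|$, the first inequality in
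(\ref{twosided}) shows that $\sum h_m<\infty$. The second then shows that each
$\Lambda_n$ is a bounded operator on all of $E$. Thus $V=\Lambda_0^{-1}(M)$ is
closed.
\end{proof}

\begin{prop}\label{full}
If $M\neq0$, then $V=E$.
\end{prop}
\begin{proof}
By (a) and the invariance of $M_n$ under the $\Pi_{\delta}$, the closed subspace
$V$ is invariant under multiplication by the indicator of every cylinder. These
indicators generate $L^{\infty}(\mu)$ as a von Neumann algebra. So $V$ consists of
the functions supported on some measurable set $\Sigma$.

Suppose $\mu(\Sigma)<1$. By the martingale convergence theorem, for every large
$n$ there is $\beta\in\cC_{n-1}$ with $\mu(\Sigma\cap\beta)\leq\mu(\beta)/4$. The
set $A$ of children $\delta$ of $\beta$ with
$\mu(\Sigma\cap\delta)\leq\mu(\delta)/2$ then has at least $L_n/2$ elements. If
$f\in V$ and $\delta\in A$, the Cauchy--Schwarz inequality gives
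$|\ip{f}{e_{\delta}}|^2\leq\frac12\|1_{\delta}f\|^2$, that is,
\begin{equation}\label{oscillate}
|\ip{f}{e_{\delta}}|^2\leq\|1_{\delta}(f-P_nf)\|^2.
\end{equation}
Let $y\in Y_n$ and $t=P_ny_{\emptyset}$. Then $f=S_ny_{\emptyset}$ belongs to $V$,
with $P_nf=S_nt$ and $f-P_nf=y_{\emptyset}-t$. For any $\alpha\in\cC_{n-1}$,
inequality (\ref{oscillate}) yields
$$\|\xi_{\alpha}-y\|^2\geq\|\xi_{\alpha}-t\|^2+\|f-P_nf\|^2
\geq\|\xi_{\alpha}-t\|^2+\sum_{\delta\in A}|\ip{S_nt}{e_{\delta}}|^2.$$
The right side is at least $1$, by Proposition~\ref{split}(ii) applied in the
summand indexed by $\beta$. So $h_n\geq1$ for all large $n$, contrary to
Proposition~\ref{summable}.
\end{proof}

We have not yet used the smallness of the numbers $\kappa_n$. It completes the
argument.

\begin{theorem}\label{transitive}
The only closed hyperinvariant subspaces of $T$ are $0$ and $\cH$.
\end{theorem}
\begin{proof}
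Let $M\neq0$ and put $h=\sum_{m\geq1}h_m$, which is finite. Fix
$\alpha\in\cC_{n-1}$ and let $f=S_n\xi_{\alpha}$. By Propositions~\ref{summable}
and \ref{full}, $\Lambda_nf\in M_n$. Therefore $Y_n$ contains
$$\Gamma_n^{-1}\Lambda_nf=\xi_{\alpha}+\kappa_n(\Lambda_nf-f).$$
From (\ref{twosided}) and (\ref{kappa}) we get
$$\operatorname{dist}(\xi_{\alpha},Y_n)^2\leq\kappa_n^2\|S_n\xi_{\alpha}\|^2h
\leq2^{-n-1}h.$$
Thus $h_n\leq2^{-n-1}h$ for all $n\geq1$. Summing gives $h\leq h/2$, so $h=0$.

It follows that $\Lambda_nf=f$ for all $f$, and so $E\subset M_n$ for every $n$.
We claim that each $M_n$ contains the summand indexed by any word occurring in
$\cH_n$. We have just proved this for the empty word. If the summand indexed by
$u$ lies in $M_{|\alpha|+1}$, then it lies in $Y_{|\alpha|+1}$, because
$\Gamma_{|\alpha|+1}$ maps it onto itself. By (c), the summand indexed by
$\alpha u$ then lies in $M_n$ for $n\leq|\alpha|$. The claim follows by induction
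on length, and $M=\cH$.
\end{proof}

\subsection{PERTURBATIONS OF A GIVEN NORMAL OPERATOR}
It remains to replace $D'$ by a prescribed operator.

\begin{theorem}\label{main}
Let $D$ be a diagonal operator on a separable complex Hilbert space, whose
spectrum is the closure of a bounded domain. Let $\cI\neq\cS_1$ be a symmetrically
normed ideal and let $\gamma>0$. There is $K\in\cI$ such that:
\begin{itemize}
\item[(i)] $\|K\|_{\cI}<\gamma$.
\item[(ii)] The self-commutator of $D+K$ has trace norm less than $\gamma$.
\item[(iii)] $D+K$ is not a scalar, and has no non-trivial closed hyperinvariant
subspace.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\sigma(D)=\overline G$, and take $T$ and $D'$ from Proposition~\ref{defT}.
The eigenvalue sequences of $D$ and $D'$ are dense in $\overline G$, and remain so
when finitely many terms are removed. We can therefore match them bijectively, by
going back and forth, so that the members of the $k$th pair differ by at most
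$2^{-k}\eps$. This gives a unitary $W$ with $\|WD'W^*-D\|_1\leq\eps$. Put
$K=WTW^*-D$. Then $\|K\|_{\cI}\leq14\eps$, and (i) and (ii) hold when $\eps$ is
small. The essential spectrum of $D+K$ is $\overline G$, so $D+K$ is not a scalar,
and Theorem~\ref{transitive} gives the rest of (iii).
\end{proof}

A single $K$ can be chosen in every $\cS_p$, $p>1$. For this, take $\cI$ to be the
ideal with norm $\sup_n\big(\sum_{j\leq n}\mu_j(X)\big/\sum_{j\leq n}1/j\big)$,
where the $\mu_j(X)$ are the singular values of $X$.

\begin{cor}\label{sharp}
Let $D$ be as in Theorem~\ref{main} and let $\cI$ be any symmetrically normed
ideal. Then $D+K$ has a non-trivial closed hyperinvariant subspace for every
$K\in\cI$ if and only if $\cI=\cS_1$.
\end{cor}
\begin{proof}
Necessity is Theorem~\ref{main}. Since $\sigma(D)$ has Hausdorff dimension two,
sufficiency is Theorem 1.3 of \cite{GJWZ}, quoted in Section 1.
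\end{proof}

For Hilbert--Schmidt perturbations the normal operator need not be diagonal.

\begin{cor}\label{normal}
Let $A$ be a normal operator on a separable complex Hilbert space, whose spectrum
is the closure of a bounded domain. There are operators $K$ of arbitrarily small
Hilbert--Schmidt norm such that $A+K$ is almost normal and has no non-trivial
closed hyperinvariant subspace.
\end{cor}
\begin{proof}
By Voiculescu's theorem \cite{Vo}, there is a diagonal operator $D_0$ with
$\|A-D_0\|_2$ as small as we like. Let $D_0x_i=d_ix_i$, with $\{x_i\}$ an
orthonormal basis. Since $A$ is normal,
$\operatorname{dist}(d_i,\sigma(A))\leq\|(A-D_0)x_i\|$. Moving each $d_i$ to a
nearest point of $\sigma(A)$ thus gives a diagonal $D$ with
$\|A-D\|_2\leq2\|A-D_0\|_2$. As $\sigma(A)$ has no isolated points,
$$\sigma(A)=\sigma_e(A)=\sigma_e(D)\subset\sigma(D)\subset\sigma(A).$$
Apply Theorem~\ref{main} to $D$, with $\cI=\cS_2$.
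\end{proof}

\noindent{\bf Remark 1.} Some hypothesis on the spectrum is needed in
Theorem~\ref{main}. If $\sigma(D)$ is disconnected, every small perturbation of
$D$ has a non-trivial Riesz projection. If $\sigma(D)$ is a smooth arc, the
conclusion fails for the Schatten classes, by the results in \cite{RR} mentioned
in Section 1.

\vspace{.1in}

\noindent{\bf Remark 2.} By Lemma~\ref{selfsim}, $T$ commutes with many
non-trivial idempotents, and their ranges are invariant subspaces. So
``hyperinvariant'' cannot be replaced by ``invariant'' in
Theorem~\ref{transitive}.

\end{document}
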